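\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\StatementA}{Let $n\geq4$, let $h$ be a bounded measurable
metric on $S^n$, and let $\delta>0$. Then there is an $L^\infty$
conformally compact Einstein metric $g_+$ on the ball $B^{n+1}$ with
conformal infinity $[h]$. Its sectional curvatures lie in
$(-1-\delta,-1+\delta)$ and tend uniformly to $-1$ at infinity. The
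compactification $\rho^2g_+$ is in $W^{1,1}$, and its trace is its
nontangential limit. The bi-Lipschitz constant between $g_+$ and the
hyperbolic metric is bounded in terms of $n$ and the bounds for $h$.}

\newcommand{\StatementB}{Let $n\geq4$ and let $h$ be a $C^\infty$ metric
on $S^n$, for instance the round metric. Then there are infinitely many
pairwise nonisometric metrics $g_+$ as in Theorem \ref{thmA}, none of
which is isometric to a $C^2$ conformally compact metric. For each of them
there is a closed set $Z\subset S^n$ of measure zero such that, near every
point of $S^n\setminus Z$, $\rho^2g_+$ is H\"older continuous up to the
boundary and $g_+$ is polyhomogeneous in suitable coordinates.}

\newcommand{\StatementC}{For each $n\geq4$ there is a constant
$\Lambda=\Lambda(n)$ with the following property. Given a $C^\infty$
metric $h$ on $S^n$ and $\delta>0$, there is a $C^\infty$ metric $h'$ with
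$\Lambda^{-1}h\leq h'\leq\Lambda h$, equal to $h$ outside a set of measure
less than $\delta$, such that $[h']$ is the conformal infinity of a $C^2$
conformally compact Einstein metric on $B^{n+1}$ with sectional curvatures
in $(-1-\delta,-1+\delta)$.}

\newcommand{\StatementD}{Let $\Mb$ have dimension $n+1\geq5$, and let
$g_0$ be a $C^\infty$ conformally compact Einstein metric on $M$ for which
$\Delta_L+2n$ has no $L^2$ kernel. Let $h$ be any bounded measurable
metric on $\partial M$. Then $g_0$ is the limit, in $C^2$ on compact sets,
of $L^\infty$ conformally compact Einstein metrics which all have
conformal infinity $[h]$ and are uniformly bi-Lipschitz to $g_0$.}

\begin{document}

\title{Existence and Failure of Boundary Regularity for Einstein Metrics
with Bounded Compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Einstein metrics whose conformal compactification is required
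only to be bounded. In dimensions five and higher, we prove that every
bounded measurable conformal structure on the sphere is the conformal
infinity of such a metric on the ball, with sectional curvature as close
to $-1$ as desired. Uniqueness and boundary regularity both fail in this
class, even for the round sphere. The construction also shows that every
smooth conformal class on the sphere lies within a distance, depending
only on the dimension, of the conformal infinity of a classical
conformally compact Einstein metric. The method is a convex integration
scheme for the boundary metric, each step of which is accompanied by an
exact solution of the Einstein equation.
\end{abstract}

\section{Introduction}

A conformally compact Einstein metric determines a conformal structure at
infinity, and the uses of these metrics in conformal geometry \cite{FG}
and in the AdS/CFT correspondence \cite{Witten} depend on reversing this
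assignment. One would like to know whether a given conformal structure
comes from an Einstein metric, whether that metric is unique, and whether
it is as regular at the boundary as its data. This paper answers the three
questions, in dimensions five and higher, for metrics on the ball whose
compactification is required only to be bounded. Existence always holds,
while uniqueness and regularity fail.

The first general existence theorem is due to Graham and Lee \cite{GL},
who treated conformal classes near the round one. It was extended to
perturbations of other metrics in \cite{Biquard,Lee} and to less regular
data in \cite{BL}. The theory for large data has mostly concerned
dimension four and boundaries of positive scalar curvature; see
\cite{And08} and the recent papers \cite{CG,Loren,MWYZ}. In higher
dimensions the classical problem is not always solvable, since for
$k\geq2$ there are conformal classes on $S^{4k-1}$ with no conformally
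compact Einstein filling on the ball \cite{GH,GHS}. As for uniqueness, the
only classical filling of the round sphere is hyperbolic space
\cite{Qing,LQS}.

Boundary regularity was studied by Anderson \cite{And03} in dimension
four. Chru\'sciel, Delay, Lee, and Skinner \cite{CDLS} proved that a $C^2$
conformally compact Einstein metric with smooth conformal infinity is
polyhomogeneous in suitable coordinates. Helliwell \cite{Hel} proved local
and finite regularity theorems in even dimensions, and drew attention to
the amount of a priori regularity that such theorems require. The a priori
hypotheses were lowered by Biquard and Herzlich \cite{BH} and by Jin
\cite{Jin}. Each of these results starts from a compactification that is
at least H\"older continuous.

Let $\Mb$ be a compact connected $C^\infty$ manifold with boundary, of
dimension $n+1$, with interior $M$ and $C^\infty$ defining function
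$\rho$. By an Einstein metric we mean a smooth metric $g_+$ on $M$ with
$\Ric(g_+)=-ng_+$. A \emph{bounded measurable metric} on a compact
manifold is a measurable field of inner products lying between two
positive multiples of a smooth metric. We call $g_+$ \emph{$L^\infty$
conformally compact} if $\rho^2g_+$ is such a metric on $\Mb$. Then $g_+$
is complete, and on the ball the condition says exactly that $g_+$ is
bi-Lipschitz to the hyperbolic metric. We say that $g_+$ has
\emph{conformal infinity} $[h]$ if, at almost every point of $\partial M$,
$\rho^2g_+$ has a nontangential limit whose restriction to $T\partial M$
is a multiple of $h$.

This class is natural for the problem because its bounds are invariant
under dilation about a boundary point. It is also the class in which the
model problems behave well. A bounded harmonic function is determined by
its almost everywhere boundary values and is smooth up to the boundary if
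they are. When $n=2$, bounded measurable conformal structures are the data
of the Ahlfors--Bers theorem \cite{AB}, which underlies the deformation
theory of hyperbolic three-manifolds. Our first two results show that for
$n\geq4$ the existence part of this picture survives and the rest does
not.

\begin{main}\label{thmA}\StatementA\end{main}

\begin{main}\label{thmB}\StatementB\end{main}

Theorem \ref{thmA} has no smallness, symmetry, or curvature hypothesis. In
particular it applies to the obstructed classes of \cite{GH,GHS}. Theorem
\ref{thmB} shows that, in dimensions five and higher, the a priori
hypotheses of \cite{CDLS,Hel,BH} and of \cite{Qing,LQS} cannot be lowered
to $L^\infty\cap W^{1,1}$. This remains so even if one also assumes that
the curvature is negative and tends to $-1$. The failure is intrinsic, and
no change of coordinates repairs it.

Stopping the construction after finitely many steps gives a result about
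the classical problem: the conformal classes for which it is solvable are
coarsely dense among all conformal classes.

\begin{main}\label{thmC}\StatementC\end{main}

By \cite{CDLS}, these metrics are polyhomogeneous in suitable coordinates.
By \cite{GH}, one cannot take $\Lambda=1$ in general. Our last result
shows that the ball plays no special role, and that in the bounded class
the conformal infinity exerts no control on the interior. Here $\Delta_L$
is the Lichnerowicz Laplacian.

\begin{main}\label{thmD}\StatementD\end{main}

The proofs rest on a second order effect. A small, rapid oscillation of
the boundary metric dies out in a thin layer, but it leaves behind a
change of length in the direction of oscillation. If we compensate for
that change at the boundary, we obtain a new Einstein metric which is as
close as we like to the old one on compact sets, although the boundary
metric has moved by a definite amount. When $n\geq4$ there is room to make
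the oscillation tangent to the spheres about a target metric, while the
compensation points toward the target. This lets us steer the boundary
metric without ever losing its bounds. There is no such room when $n=3$,
and we do not know whether the theorems hold in that dimension.

The iteration of corrugations at separated frequencies goes back to Nash
\cite{Nash} and Gromov \cite{Gromov}, and its use against elliptic
regularity to M\"uller and \v{S}ver\'ak \cite{MS}. The back-reaction of
short gravitational waves is familiar in relativity \cite{Burnett}, and a
rescaling of lengths in the interior caused by a periodic boundary metric
has been observed in holography \cite{DGP}. The nearest analogue of our
scheme that we know is the work of Coiculescu and Palasek \cite{CP}, where
a cascade from high to low frequencies gives distinct smooth solutions of
the Navier--Stokes equations with the same scale critical data. The linear
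theory and the gauge fixing that we use are those of \cite{GL,Biquard,Lee}.

Section \ref{Background} sets up the function spaces and a perturbation
lemma. In Section \ref{Model} we construct a periodic Einstein metric on
the half space and compute the change of length. In Section
\ref{Corrugating} we graft it onto a given Einstein metric. Section
\ref{Steering}, which takes place entirely on the boundary, shows how the
resulting moves reach any target. The theorems are proved in Section
\ref{Proofs}.

\section{Background}\label{Background}

Here we fix notation and describe the class of Einstein metrics within
which the iteration runs. From now on $n\geq4$.

\subsection{Preliminaries and Main Definitions}

Fix a finite atlas of $\partial M$ and a collar with coordinates
$(y,\rho)$, and assume $\rho\leq1$ on $\Mb$. The \emph{rescaled chart}
centered at $(y_0,\rho_0)$ has coordinates $((y-y_0)/\rho_0,\rho/\rho_0)$
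on the set $|y-y_0|<\rho_0$, $\rho_0/2<\rho<2\rho_0$. Away from the
boundary we use finitely many fixed charts. Fix $\alpha=1/2$. For a
symmetric two-tensor $k$, let $|k|_m$ be the function on $M$ whose value
at a point is the $C^{m,\alpha}$ norm of the components of $k$ in the
chart centered there. Thus $|k|_m$ measures the components of $\rho^2k$
and their derivatives with respect to $\rho\partial_y$ and
$\rho\partial_\rho$. We use the same notation on the upper half space,
whose hyperbolic metric we denote by $g_H$.

The space $C^{m,\alpha}_s$ consists of the $k$ for which $\rho^{-s}|k|_m$
is bounded. Let $\X^m$ be the closed subspace of $C^{m,\alpha}_{1/2}$ on
which $\rho^{-1/2}|k|_m\to0$ as $\rho\to0$, with norm
$\|k\|_m=\sup\rho^{-1/2}|k|_m$. Tensors with compact support are dense in
$\X^m$. We write
\[
\E(g)=\Ric(g)+ng,\qquad L_g=\Delta_L+2n.
\]
For a smooth metric $h$ on $\partial M$, let $b_h$ be a smooth metric on
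$M$ equal to $\rho^{-2}(d\rho^2+h)$ near the boundary. An Einstein metric
$g$ is \emph{admissible, with boundary metric $h$}, if $g-b_h\in\X^m$ for
all $m$ and $L_g:\X^2\to\X^0$ is an isomorphism.

We need the following, which is contained in Theorems A and C and
Proposition D of \cite{Lee}.

\begin{thm}[Lee]\label{Lee}
Let $g$ be $C^\infty$ conformally compact, with $|d\rho|_{\rho^2g}=1$ on
$\partial M$. For $0<s<n$, the operator $L_g:C^{2,\alpha}_s\to
C^{0,\alpha}_s$ is Fredholm of index zero, and its kernel is its $L^2$
kernel. This kernel is trivial for the hyperbolic metric on the ball.
\end{thm}

A metric $g_0$ as in Theorem \ref{thmD}, and in particular the hyperbolic
metric, is admissible if we take $\rho$ to be a geodesic defining function
and use its geodesic collar \cite{GL}. Indeed, $L_{g_0}^{-1}$ is bounded
at weight $1/2$ and maps compactly supported tensors into
$C^{2,\alpha}_1\subset\X^2$.

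\begin{lemma}\label{halfspace}
There are $c_0,C>0$, depending only on $n$, such that if $G$ is a metric
on the half space $\{x>0\}$ with $|G-g_H|_2\leq c_0$, then
\[
\sup x^{-1/2}|k|_2\leq C\sup x^{-1/2}|L_Gk|_0
\]
for all compactly supported $k$ of class $C^{2,\alpha}$.
\end{lemma}

\begin{proof}
First let $G=g_H$. The two sides scale alike under dilations, so we may
assume that $k$ is supported in the unit half ball. There $x$ is
comparable to a defining function of the ball model, and Theorem \ref{Lee}
applies. For general $G$ we have $|(L_G-L_{g_H})k|_0\leq Cc_0|k|_2$, which
is absorbed when $c_0$ is small.
\end{proof}

\subsection{Correcting Approximate Solutions}

\begin{lemma}\label{correct}
Let $g_i$ be smooth metrics on $M$ whose components and inverses are
bounded in rescaled charts, with each derivative, uniformly in $i$.
Suppose that $L_{g_i}:\X^2\to\X^0$ has a uniformly bounded inverse and
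that $\E(g_i)\to0$ in $\X^m$ for every $m$. Then for large $i$ there is
$k_i\in\bigcap_m\X^m$ such that $g_i+k_i$ is Einstein, $\|k_i\|_m\to0$ for
every $m$, and
\begin{equation}\label{quadratic}
|L_{g_i}k_i+2\E(g_i)|_0\leq C|k_i|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $g=g_i$ and let $\mathcal{B}_gk=-\dv_gk+\frac12d\,\tr_gk$ be the
Bianchi operator. With $\nabla^{s}$ the symmetrized covariant derivative,
consider
\[
\mathcal{F}(k)=\E(g+k)+\nabla^{s}_{g+k}\mathcal{B}_gk
=\E(g)+\tfrac12L_gk+\mathcal{Q}(k).
\]
By the formula for the linearized Ricci tensor, $\mathcal{Q}$ vanishes to
second order, so for small $k,k'$
\[
|\mathcal{Q}(k)-\mathcal{Q}(k')|_0\leq C(|k|_2+|k'|_2)|k-k'|_2.
\]
The contraction mapping theorem gives a zero $k\in\X^2$ of $\mathcal{F}$
with $\|k\|_2\leq C\|\E(g)\|_0$, and \eqref{quadratic} holds. The equation
$\mathcal{F}(k)-\mathcal{F}(0)=-\E(g)$ can be read as a linear elliptic
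system for $k$ whose coefficients depend smoothly on $k$ and $\partial k$.
Interior Schauder estimates in rescaled charts then show, by induction on
$m$, that $k_i\in\X^m$ and $\|k_i\|_m\to0$.

Let $\omega=\mathcal{B}_gk$. Applying $\mathcal{B}_{g+k}$ to
$\mathcal{F}(k)=0$ gives $\nabla^*\nabla\omega=\Ric(\omega)$ for the
metric $g+k$. For large $i$ this metric has negative Ricci curvature.
Since $|\omega|\to0$ at infinity, the maximum principle gives $\omega=0$,
and hence $\E(g+k)=0$.
\end{proof}

\begin{lemma}\label{upgrade}
Let $g$ be admissible with boundary metric $h$. Then there are $C^2$
conformally compact Einstein metrics $g'$ with conformal infinity $[h]$
and with $\|g'-g\|_2$ arbitrarily small.
\end{lemma}

\begin{proof}
Near the boundary let $\hat g=\rho^{-2}(d\rho^2+h-\rho^2P_h)$, where $P_h$
is the Schouten tensor. These are the first terms of the expansion of
\cite{FG}, and $|\E(\hat g)|_0=O(\rho^3)$. Using a cutoff function of
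$\rho/\tau$, form a metric $g_\tau$ equal to $\hat g$ for $\rho\leq\tau$
and to $g$ for $\rho\geq2\tau$. Then $\|g_\tau-g\|_m\to0$ for every $m$ as
$\tau\to0$, so Lemma \ref{correct} gives an Einstein metric $g'=g_\tau+k$.

Theorem \ref{Lee} applies to $g_\tau$. The $L^2$ kernel of $L_{g_\tau}$
lies in $C^{2,\alpha}_1\subset\X^2$ and is therefore trivial, so
$L_{g_\tau}$ is an isomorphism at every weight in $(0,n)$. By
\eqref{quadratic}, $k\in C^{2,\alpha}_s$ implies $k\in
C^{2,\alpha}_{\min(2s,3)}$. Thus $k\in C^{2,\alpha}_3$, and $\rho^2k$
extends to a $C^2$ tensor vanishing on $\partial M$.
\end{proof}

\section{A Periodic Einstein Metric on the Half Space}\label{Model}

In this section we construct the building block. Call a smooth function of
$(\eps,x,\theta)\in[-\eps_0,\eps_0]\times(0,\infty)\times\R/2\pi\mathbb{Z}$
a \emph{layer function} if it vanishes at $\eps=0$ and every function $F$
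obtained from it by applying $\partial_\eps$, $\partial_\theta$, and
$x\partial_x$ any number of times satisfies
\[
|F|+|\partial_xF|\leq C_Fe^{-x/4}.
\]
A layer function has smooth boundary values at $x=0$, and differs from
them by $O(x)$ together with all such derivatives. For a symmetric
endomorphism $A$ we write $|A|^2=\tr A^2$.

\begin{prop}\label{model}
There are $\eps_0,\kappa>0$, an open interval $I$, and layer functions
$T_{00}$, $T_{01}$, $T_{11}$, $U$, $W$, all depending only on $n$, with
the following properties.
\begin{enumerate}
\item[(a)] For every symmetric endomorphism $A$ of $\R^{n-1}$ with
$\tr A=0$ and $|A|=1$, the metric
\[
G=x^{-2}\Bigl((1+T_{00})dx^2+2T_{01}dx\,d\theta+(1+T_{11})d\theta^2
+\langle e^{2(UA+W)}dz,dz\rangle\Bigr)
\]
is Einstein. It does not have constant curvature if $\eps\neq0$.
\item[(b)] There is a smooth function $\beta(\eps)$, with
$\kappa\eps^2\leq\beta(\eps)\leq|\eps|$, such that at $x=0$
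\[
T_{00}=T_{01}=0,\qquad 1+T_{11}=e^{-2\beta+2\beta/n},\qquad W=\beta/n.
\]
\item[(c)] The function $U(\eps,0,\cdot)$ has range $[-|\eps|,|\eps|]$ and
is equal to $\eps$ on $I$.
\end{enumerate}
\end{prop}

The metric $G$ approaches $g_H$ exponentially as $x\to\infty$. At the
boundary, $U$ is the oscillation and $\beta$ is the compensating change of
length. The plateau in (c) will allow us to reach a target exactly on open
sets. Since $|G-g_H|_2\leq C|\eps|$, we may shrink $\eps_0$ so that
$G\geq\frac12g_H$ and Lemma \ref{halfspace} applies to $G$. We also assume
$2(n+1)\eps_0\leq1$.

To prove the proposition, we reduce the Einstein equation to a system in
two variables, solve that system, and then adjust the coordinates.

\subsection{The Reduced System}

Take $A$ diagonal, with entries $a_i$. For functions $u$, $\phi$, and
$V>0$ of $(x,y)\in(0,\infty)\times\R$, consider
\begin{equation}\label{ansatz}
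G=\gamma+x^{-2}\sum_ie^{2a_iu}dz_i^2,\qquad
\gamma=x^{-2}e^\phi(V^{-1}dx^2+V\,dy^2).
\end{equation}

\begin{lemma}\label{reduction}
Suppose that $u$, $\phi$, and $V-1$ are smooth and tend to zero with their
first derivatives as $x\to\infty$. With $Q=u_x^2-V^{-2}u_y^2$, suppose
that
\begin{align}
(x^{1-n}Vu_x)_x+x^{1-n}(V^{-1}u_y)_y&=0,\label{equ}\\
xV_x&=n(V-e^\phi),\label{eqV}\\
(n-1)\phi_x&=-xQ.\label{eqphi}
\end{align}
Then \eqref{ansatz} is Einstein.
\end{lemma}

\begin{proof}
Let $r=1/x$. The metric is a multiply warped product with warping
functions $re^{a_iu}$. Since $\sum a_i=0$ and $\sum a_i^2=1$, its Ricci
tensor on the base is $K_\gamma\gamma-(n-1)r^{-1}\nabla^2r-du^2$. On the
unit vector along $z_i$ it is $-r^{1-n}\dv_\gamma(r^{n-1}\nabla(\log
r+a_iu))$, and its other components vanish. Hence $\E(G)=\Theta\gamma$ for
some function $\Theta$, provided that
\[
\dv_\gamma(r^{n-1}\nabla u)=0,\qquad\dv_\gamma(r^{n-2}\nabla r)=nr^{n-1},
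\]
and the trace free part of $(n-1)\nabla^2r+r\,du^2$ vanishes. The first
two conditions are \eqref{equ} and \eqref{eqV}.

For the third, write $\gamma=F^{-1}dr^2+Fe^{2\phi}dy^2$ with
$F=r^2Ve^{-\phi}$. In the associated orthonormal frame the diagonal
entries of $\nabla^2r$ are $F_r/2$ and $F_r/2+F\phi_r$, while
$\nabla^2r(\partial_r,\partial_y)=F_y/2F$. So the third condition consists
of \eqref{eqphi} and the vanishing of
\[
Y=(n-1)x^{-n}(V_y-V\phi_y)-2x^{1-n}Vu_xu_y.
\]
Equation \eqref{eqV} says $(x^{-n}V)_x=-nx^{-n-1}e^\phi$. Together with
\eqref{equ} and \eqref{eqphi}, this gives
\[
Y_x=x^{1-n}\bigl(VQ_y+2u_y(V^{-1}u_y)_y-2Vu_xu_{xy}\bigr)=0.
\]
As $Y\to0$ when $x\to\infty$, we have $Y=0$. Finally, the contracted
Bianchi identity for $\E(G)=\Theta\gamma$ reads
$d\Theta+(n-1)\Theta\,d\log r=d\Theta$, so $\Theta=0$.
\end{proof}

\subsection{Solving the System}

Let $\A$ be the space of real functions $F=\sum_{k\in\mathbb{Z}}F_k(x)e^{iky}$,
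with $F_k$ continuous on $(0,\infty)$, for which
\[
\|F\|=\sum_ke^{\sqrt{|k|}}\sup_{x>0}e^{x/2}|F_k(x)|<\infty.
\]
The weight in $k$ is submultiplicative, so $\|(1+x)FF'\|\leq
C\|F\|\|F'\|$. Let $\A_{\rm odd}$ and $\A_{\rm even}$ be the subspaces in
which only odd, respectively even, $k$ occur. With their natural norms,
\begin{align*}
\mathcal{U}&=\{u\in\A_{\rm odd}:u_{xx},\,u_{xy},\,u_{yy},\,u_x/x\in\A\},\\
\mathcal{V}&=\{F\in\A_{\rm even}:F_x,\,F_y\in\A\}
\end{align*}
are Banach spaces, and $\mathcal{V}$ is an algebra. Since $|k|\geq1$ for
odd $k$, the first derivatives of an element of $\mathcal{U}$ are also in
$\A$. Let $\mathcal{U}_0$ be the subspace of $\mathcal{U}$ on which
$u|_{x=0}=0$, and let
\[
\mathcal{D}u=u_{xx}-(n-1)x^{-1}u_x+u_{yy}.
\]

\begin{lemma}\label{bessel}
The operator $\mathcal{D}:\mathcal{U}_0\to\A_{\rm odd}$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\nu=n/2$. With $t=|k|x$ and $u_k(x)=k^{-2}w(t)$, the equation for the
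$k$th mode is $w''-(n-1)w'/t-w=F(t)$. We may assume $|F|\leq e^{-\sigma
t}$, where $\sigma=1/(2|k|)\leq1/2$. The homogeneous solutions are $t^\nu
I_\nu(t)$, which is unbounded, and $t^\nu K_\nu(t)$, which is nonzero at
$t=0$. This proves injectivity. A particular solution is
\[
w=-t^\nu K_\nu(t)\int_0^ts^{1-\nu}I_\nu(s)F\,ds
-t^\nu I_\nu(t)\int_t^\infty s^{1-\nu}K_\nu(s)F\,ds.
\]
Recall that $(t^\nu K_\nu)'=-t^\nu K_{\nu-1}$ and $(t^\nu I_\nu)'=t^\nu
I_{\nu-1}$. For $t\leq1$ the two integrals are $O(t^2)$ and $O(t^{2-n})$,
so $w=O(t^2)$ and $w'=O(t)$. For $t\geq1$, the functions $I$ are
$O(t^{-1/2}e^t)$ and the functions $K$ are $O(t^{-1/2}e^{-t})$, so $w$ and
$w'$ are $O(e^{-\sigma t})$, uniformly for $\sigma\leq1/2$. Using the
equation for $w''$, we get
\[
|w|+|w'|+|w'|/t+|w''|\leq Ce^{-\sigma t}
\]
with $C$ independent of $k$. Summing over $k$ proves the lemma.
\end{proof}

Choose a bump function of Gevrey class $3/2$, with values in $[0,1]$,
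supported in $(-\pi/2,\pi/2)$ and equal to $1$ near $0$. Extend it to a
function $p$ with $p(y+\pi)=-p(y)$. Then $p$ has only odd modes, and
$|p_k|\leq Ce^{-c|k|^{2/3}}$. Let $f$ be the multiple of $t^\nu K_\nu(t)$
with $f(0)=1$, and set
\[
v=\sum_kp_kf(|k|x)e^{iky}.
\]
Then $v\in\mathcal{U}$, $\mathcal{D}v=0$, and $v|_{x=0}=p$.

We look for $u=\eps v+w$ with $w\in\mathcal{U}_0$, and for
$V\in1+\mathcal{V}$. Define
\begin{equation}\label{phidef}
\phi(x,y)=\frac1{n-1}\int_x^\infty sQ(s,y)\,ds.
\end{equation}
By the product estimate, $xQ$ and $xQ_y$ are in $\A_{\rm even}$, so
$\phi\in\mathcal{V}$. Equations \eqref{equ}--\eqref{eqphi} will hold if
\begin{align}
w&=\mathcal{D}^{-1}\bigl(u_{yy}-V^{-1}(V^{-1}u_y)_y-V^{-1}V_xu_x\bigr),
\nonumber\\
V-1&=n\int_1^\infty t^{-n-1}\bigl(e^{\phi(tx,y)}-1\bigr)\,dt.\label{Vint}
\end{align}
Dilation by $t\geq1$ has norm at most $t$ on $\mathcal{V}$. The right hand
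sides therefore define an analytic map of $(u,V-1)$, from a neighborhood
of zero in $\mathcal{U}\times\mathcal{V}$ to
$\mathcal{U}_0\times\mathcal{V}$, which vanishes to second order. The
implicit function theorem gives a solution, analytic in $\eps$ for small
$\eps$, with $w$, $V-1$, and $\phi$ all $O(\eps^2)$.

The functions $u$, $\phi$, and $V-1$ are layer functions of $(\eps,x,y)$.
Indeed, they and their first $x$ derivatives are $O(e^{-x/2})$ together
with all derivatives in $\eps$ and $y$. We also have \eqref{eqphi} and
\begin{align*}
x\partial_xu_x&=(n-1)u_x-xV^{-1}V_xu_x-xV^{-1}(V^{-1}u_y)_y,\\
x\partial_xV_x&=(n-1)V_x-ne^\phi\phi_x.
\end{align*}
By induction, applying $x\partial_x$ repeatedly costs at most a power of
$1+x$ in these bounds.

\subsection{The Change of Length}

\begin{proof}[Proof of Proposition \ref{model}]
By Lemma \ref{reduction}, the solution just found gives an Einstein metric
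\eqref{ansatz} for every diagonal $A$, and hence, after a rotation of $z$,
for every $A$. By \eqref{Vint}, $V=e^\phi$ at $x=0$, so that there
\[
x^2G=dx^2+e^{2\phi(0,y)}dy^2+\langle e^{2\eps p(y)A}dz,dz\rangle.
\]
Let $e^{-\beta}$ be the mean of $e^{\phi(0,y)}$ over a period. By
\eqref{phidef} and Parseval's identity,
\[
\beta=\frac{\eps^2}{n-1}\sum_k|p_k|^2\int_0^\infty t\,(f^2-f'^2)\,dt
+O(\eps^3).
\]
The integral is positive because $|f'|/f=K_{\nu-1}/K_\nu<1$. This gives
the bounds on $\beta$ for small $\eps$.

Let $y=\theta+\sigma(\eps,\theta)$ be the inverse of
$\theta=e^\beta\int_0^ye^{\phi(0,s)}ds$. The function $\sigma$ is periodic
and is $O(\eps^2)$ with each $\theta$ derivative. Take a smooth function
$\chi$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$, and pull $G$ back
by
\[
(x,\theta)\longmapsto\bigl(xe^{-\chi(x)\beta/n},\
\theta+\chi(x)\sigma(\eps,\theta)\bigr),
\]
which is a diffeomorphism for small $\eps$. The result has the form in
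(a), with $U$ the pullback of $u$ and $W=\chi\beta/n$. Its coefficients
are layer functions and satisfy (b). Since $U(\eps,0,\theta)=\eps
p(\theta+\sigma)$, property (c) holds for a small interval $I$ about $0$.

Finally, in \eqref{ansatz} the plane spanned by $\partial_{z_i}$ and
$\partial_{z_j}$ has curvature
\[
-\langle\nabla(\log r+a_iu),\nabla(\log r+a_ju)\rangle_\gamma
=-1+\eps(a_i+a_j)xv_x+O(\eps^2).
\]
As $\sum_{i<j}(a_i+a_j)^2=n-3$ and $v_x\not\equiv0$, these curvatures are
not all identically $-1$ for small $\eps\neq0$, uniformly in $A$.
\end{proof}

\section{Corrugating the Conformal Infinity}\label{Corrugating}

We now place the metrics of Proposition \ref{model}, at a very small
scale, along the boundary of an admissible metric.

Let $h$ be an inner product and $\xi$ a nonzero covector. A
\emph{polarization} for $(h,\xi)$ is an $h$-symmetric endomorphism $A$
with $\tr A=0$, $|A|=1$, and $A\xi^\sharp=0$. We write $N$ for the
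orthogonal projection onto the line through $\xi^\sharp$.

Let $h$ be a smooth metric on $\partial M$. The data of a
\emph{corrugation} of $h$ are an open set $O\subset\partial M$, a smooth
function $\psi$ on $O$ with $d\psi\neq0$, a smooth field $A$ of
polarizations for $(h,d\psi)$, and an \emph{amplitude} $\eps\in
C^\infty_c(O)$ with $|\eps|\leq\eps_0$. Its output at \emph{frequency}
$\lambda$ is the smooth metric
\begin{equation}\label{move}
h^\lambda=h(e^{2\Sigma}\cdot,\cdot),\qquad
\Sigma=U(\eps,0,\lambda\psi)A-\beta(\eps)\bigl(N-\tfrac1n\bigr).
\end{equation}
Note that $\tr\,\Sigma=0$ and $|\Sigma|\leq2|\eps|$. With
$\vartheta=d\psi/|d\psi|_h$, define
\begin{align*}
E(y,x,\theta)={}&T_{00}\,d\rho^2+2T_{01}\,d\rho\,\vartheta
+T_{11}\,\vartheta^2\\
&+h\bigl((e^{2(UA+W)}-1)(1-N)\,\cdot,\cdot\bigr),
\end{align*}
where the layer functions are evaluated at $(\eps(y),x,\theta)$. Let
$\chi(\rho)$ be a fixed cutoff, supported in the collar and equal to $1$
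near $\rho=0$, and set
\[
E_\lambda=\chi(\rho)\,E\bigl(y,\lambda|d\psi|_h\rho,\lambda\psi\bigr),
\qquad e_\lambda=\rho^{-2}E_\lambda,
\]
extended by zero. By Proposition \ref{model}(b), $h+E_\lambda=h^\lambda$
at $\rho=0$.

\begin{prop}\label{graft}
Let $g$ be admissible with boundary metric $h$, and fix the data of a
corrugation of $h$. For all large $\lambda$ there is a tensor
$k_\lambda\in\bigcap_m\X^m$ such that $g+e_\lambda+k_\lambda$ is
admissible with boundary metric $h^\lambda$. As $\lambda\to\infty$, we
have $\|k_\lambda\|_m\to0$ for every $m$.
\end{prop}

The essential feature is that the bound $\eps_0$ on the amplitude does not
depend on $g$. Only the frequency does. In this section, constants may
depend on $g$ and the data unless we say otherwise, but never on
$\lambda$.

\subsection{The Approximate Solution}

Put $x=\lambda|d\psi|_h\rho$ and $\theta=\lambda\psi$. On
$E(y,x,\theta)$, the field $\rho\partial_\rho$ acts as $x\partial_x$. The
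field $\rho\partial_{y^i}$ acts as $x\vartheta_i\partial_\theta$ plus
$\rho$ times a combination of $x\partial_x$ and the derivative in the
first argument. Since the coefficients are layer functions, there is $c>0$
such that
\begin{equation}\label{edecay}
|e_\lambda|_m\leq C_me^{-c\lambda\rho}.
\end{equation}
Separating the terms that carry an extra factor of $\rho$, we also find
\begin{equation}\label{esize}
|e_\lambda|_2(y,\rho)\leq C_1|\eps(y)|+\frac C\lambda,\qquad
\int_{\Mb}|\partial E_\lambda|\leq C_1\int_{\partial M}|\eps|+\frac C\lambda.
\end{equation}
Here the integrals and $\partial$ refer to a fixed smooth metric on $\Mb$.
The constant $C_1$ depends on $h$ only through its upper and lower bounds,
and does not depend on $g$ or the data, because $\vartheta$, $A$, and $N$
have unit $h$-norm. For the second inequality, the leading terms of
$\partial E_\lambda$ are bounded by a multiple of
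$|\eps|\lambda|d\psi|_he^{-x/4}$, whose integral in $\rho$ is at most
$4|\eps|$.

Next we freeze coefficients. For this we use a finite atlas in which each
chart meeting $\supp\eps$ is relatively compact in $O$ and has $\psi$ as a
coordinate. This changes the norms only to equivalent ones. For
$y_0\in\partial M$ let
\[
b^0=\rho^{-2}(d\rho^2+h(y_0)),\qquad
e^0=\rho^{-2}E\bigl(y_0,\lambda|d\psi|_h(y_0)\rho,\lambda\psi(y)\bigr),
\]
where tensors at $y_0$ are extended with constant coefficients, and
$e^0=0$ if $\eps(y_0)=0$. A similarity with ratio $\lambda|d\psi|_h(y_0)$
carries $b^0$ to $g_H$ and $b^0+e^0$ to one of the metrics $G$. In
particular, both are Einstein. For small $\rho$ and $|y-y_0|$, the tensor
$e^0$ satisfies \eqref{edecay}, and at $(y,\rho)$ we have
\begin{equation}\label{frozen}
\begin{aligned}
|e_\lambda-e^0|_m&\leq C_m(|y-y_0|+\rho)e^{-c\lambda\rho},\\
|g-b^0|_m&\leq C_m|y-y_0|+o(\rho^{1/2}).
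\end{aligned}
\end{equation}
Let $g_\lambda=g+e_\lambda$. By \eqref{frozen} near the boundary and
\eqref{edecay} away from it, $g_\lambda$ is uniformly positive definite in
rescaled charts when $\lambda$ is large.

\begin{lemma}\label{error}
For every $m$, $\E(g_\lambda)\to0$ in $\X^m$.
\end{lemma}

\begin{proof}
At a point $(y,\rho)$ near the boundary, take $y_0=y$ and write
\[
\E(g_\lambda)=\bigl(\E(g+e_\lambda)-\E(g)\bigr)
-\bigl(\E(b^0+e^0)-\E(b^0)\bigr).
\]
Since $\E$ is a smooth function of the two-jet of the metric,
\[
|\E(g_\lambda)|_m\leq C\bigl(|e_\lambda-e^0|_{m+2}
+|g-b^0|_{m+2}|e^0|_{m+2}\bigr)
\leq\zeta_m(\rho)\rho^{1/2}e^{-c\lambda\rho}.
\]
Here $\zeta_m$ is bounded, independent of $\lambda$, and tends to zero
with $\rho$. Away from the boundary the same bound follows from
\eqref{edecay}. Finally, $\sup_\rho\zeta_m(\rho)e^{-c\lambda\rho}\to0$.
\end{proof}

\subsection{The Linearized Operator}

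\begin{lemma}\label{inverse}
For large $\lambda$, $L_{g_\lambda}:\X^2\to\X^0$ is an isomorphism, and
its inverse is bounded independently of $\lambda$.
\end{lemma}

\begin{proof}
We first prove that $\|k\|_2\leq C\|L_{g_\lambda}k\|_0$ for compactly
supported $k$. Suppose that $k$ is supported in a box $|y-y_0|<r$,
$\rho<r$. Lemma \ref{halfspace} is unaffected by dilations, so it gives
the estimate for $L_{b^0+e^0}$ with a constant independent of $y_0$, $r$,
and $\lambda$. By \eqref{frozen}, $|g_\lambda-b^0-e^0|_2\leq Cr^{1/2}$
near the box. We may therefore fix $r$, independently of $\lambda$, so
that the estimate holds for $L_{g_\lambda}$ in every such box.

Fix a finite partition of unity $\{\zeta_a(y)\}$ subordinate to the bases
of these boxes. For $\tau<r$, let $\chi_\tau$ be a fixed smooth function
of $\log\rho/\log\tau$, equal to $1$ for $\rho\leq\tau^2$ and to $0$ for
$\rho\geq\tau$. Decompose a general $k$ as
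\[
k=\sum_a\zeta_a\chi_\tau k+(1-\chi_\tau)k.
\]
The box estimate applies to each term of the sum. Near the support of the
last term, $g_\lambda\to g$ smoothly. So for $\lambda\geq\lambda(\tau)$
that term satisfies the estimate with constant $2\|L_g^{-1}\|$. In
rescaled charts, the derivatives of positive order of all these cutoffs
are $O(1/|\log\tau|)$. Commuting them with $L_{g_\lambda}$ gives
\[
\|k\|_2\leq C\|L_{g_\lambda}k\|_0+C|\log\tau|^{-1}\|k\|_2,
\]
with $C$ independent of $\tau$. Fixing $\tau$ small proves the estimate,
and by density it holds on $\X^2$.

The argument is uniform when $\eps$ is replaced by $s\eps$, $0\leq
s\leq1$. These amplitudes give a continuous path of operators from $L_g$
to $L_{g_\lambda}$, so surjectivity follows by the method of continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{graft}]
By \eqref{edecay} and Lemmas \ref{error} and \ref{inverse}, Lemma
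\ref{correct} applies to $g_\lambda$ and gives $k_\lambda$. Since
$\|k_\lambda\|_2\to0$, Lemma \ref{inverse} shows that
$L_{g_\lambda+k_\lambda}$ is also an isomorphism for large $\lambda$. For
fixed $\lambda$, the tensor $E_\lambda-E_\lambda|_{\rho=0}$ is $O(\rho)$
with all rescaled derivatives. Hence
$g_\lambda+k_\lambda-b_{h^\lambda}\in\X^m$ for all $m$.
\end{proof}

\section{Steering the Boundary Metric}\label{Steering}

In this section we study the moves \eqref{move} on their own. They
preserve the volume density, so we fix a smooth metric $h_0$ on
$\partial M$ and normalize all metrics to have its volume density $\mu$.
For inner products $h$ and $h'=h(e^{2S}\cdot,\cdot)$ with the same
determinant, put $d(h,h')=|S|$. This is the Riemannian distance of the
symmetric space $SL(n)/SO(n)$, and $e^{-2d}h\leq h'\leq e^{2d}h$. For
metrics on $\partial M$, $d(h,h')$ is a function on $\partial M$.

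A \emph{chain} is a finite or infinite sequence of corrugations, each
applied to the output of the one before. Its \emph{cost} is the function
$\sum_j|\eps_j|$. At each point, every metric in the chain is within twice
the cost of the first. When we assert that a chain with certain properties
exists, we mean that the data of each corrugation can be chosen in terms
of the preceding ones, and that \emph{any sufficiently large frequency}
may then be used. This leaves us free to impose further lower bounds on
the frequencies later.

\begin{prop}\label{steer}
Let $h$ be a bounded measurable metric with $d(h_0,h)\leq B_1$, and let
$0<t\leq\eps_0$. There is an infinite chain $h_0,h_1,\ldots$, with
amplitudes $\eps_0',\eps_1',\ldots$, none identically zero, such that:
\begin{enumerate}
\item[(a)] $d(h_j,h_0)\leq3B_1+C(n)$ for all $j$;
\item[(b)] $|\eps_j'|\leq t$, $\sup|\eps_j'|\to0$, and
$\sum_j\int|\eps_j'|\,d\mu<\infty$;
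\item[(c)] $h_j\to h$ almost everywhere;
\item[(d)] if $h$ is smooth, there is a closed null set $Z$ such that each
point outside $Z$ has a neighborhood on which $h_j=h$ and $\eps_j'=0$ for
all large $j$.
\end{enumerate}
\end{prop}

The proof alternates two procedures. One brings the metric within a fixed
distance of a smooth target $h_*$ at every point. The other makes it equal
to $h_*$ on a definite fraction of the boundary, at the price of a bounded
error elsewhere.

Both require a way to carry a polarization from one inner product to
another. Let $A$ be a polarization for $(h,\xi)$, and let $h'$ be another
inner product. On $H=\ker\xi$ write $h'=h(P^2\cdot,\cdot)$, with $P$
positive and $h$-symmetric. Define $A[h']$ to be $P^{-1}AP$ on $H$ and
zero on the $h'$-orthogonal complement of $H$. This is a polarization for
$(h',\xi)$. It is linear in $A$, smooth in all the arguments, and
unchanged when $h'$ is scaled.

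\subsection{Approaching the Target}

Let $h$ and $h_*=h(e^{2S}\cdot,\cdot)$ be inner products, with $\tr S=0$.
Call a pair $(\xi,A)$ \emph{adapted} if $\xi^\sharp$ is a unit eigenvector
for the least eigenvalue of $S$, and $A$ is a polarization for $(h,\xi)$
which commutes with $S$ and satisfies $\tr(AS)=0$.

Adapted pairs exist. In an eigenbasis of $S$ containing $\xi^\sharp$, take
$A$ diagonal. Its $n-1$ free entries are subject to two linear conditions,
and $n-1\geq3$. This is the essential use of the hypothesis $n\geq4$. Set
\[
R=4n(n+1)/\kappa.
\]

\begin{lemma}\label{algebra}
Suppose $|S|\geq R$. Let $(\xi_i,A_i)$, $1\leq i\leq l$, be adapted pairs,
with $l\leq n+1$, and let $|U_i|\leq|\eps_i|\leq\eps_0$. Starting from
$h^0=h$, define
\[
h^i=h^{i-1}(e^{2\Sigma_i}\cdot,\cdot),\qquad
\Sigma_i=U_iA_i[h^{i-1}]-\beta(\eps_i)\bigl(N_i-\tfrac1n\bigr),
\]
where $N_i$ is the projection associated with $(h^{i-1},\xi_i)$. Then
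\[
d(h^l,h_*)\leq d(h,h_*)-\frac\kappa{2n}\sum_i\eps_i^2.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the least eigenvalue of $S$. Since $\tr S=0$, we have
$\sigma\leq-|S|/n$. Suppose that the eigenspaces of $S$ are mutually
orthogonal for $h^{i-1}$, as they are for $h$. The covector $\xi_i$
vanishes on all of them except the $\sigma$-eigenspace. So its
$h^{i-1}$-dual lies in that eigenspace, $\ker\xi_i$ is invariant under
$S$, and the map $P$ used to define $A_i[h^{i-1}]$ commutes with $S$. It
follows that $\Sigma_i$ commutes with $S$, that $\tr(SA_i[h^{i-1}])=0$,
and that $\tr(SN_i)=\sigma$. The eigenspaces are then orthogonal for $h^i$
too. By induction, for every $i$,
\[
\tr(S\Sigma_i)=-\beta(\eps_i)\sigma\geq\kappa\eps_i^2|S|/n.
\]

Write $h^l=h(e^{2X}\cdot,\cdot)$. Then $e^{2X}=e^{2\Sigma_1}\cdots
e^{2\Sigma_l}$, so $X$ commutes with $S$. Taking determinants on each
eigenspace of $S$ gives $\tr(SX)=\sum\tr(S\Sigma_i)$. Also
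$|X|\leq2\sum|\eps_i|$ by the triangle inequality. Therefore
\begin{align*}
d(h^l,h_*)^2=|S-X|^2
&\leq|S|^2-\Bigl(\frac{2\kappa}n|S|-4(n+1)\Bigr)\sum\eps_i^2\\
&\leq|S|^2-\frac\kappa n|S|\sum\eps_i^2,
\end{align*}
and the result follows on taking square roots.
\end{proof}

\begin{lemma}\label{return}
Let $h$ and $h_*$ be smooth metrics with $D=d(h,h_*)\leq B$, where $B\geq
R+2$, and let $0<t\leq\eps_0$. There is a finite chain from $h$ to a
metric $h'$ with $d(h',h_*)\leq R+2$ everywhere. Its amplitudes are at
most $t$ and are supported in $\{D>R\}$, its cost is at most $C(n,B,t)$,
and all its metrics are within $B+1$ of $h_*$.
\end{lemma}

\begin{proof}
Let $\eta=\kappa t^2/4n\leq1$ and $K=\{D\geq R+1\}$. Since $\partial M$
has covering dimension $n$, for any small $r$ we can cover $K$ by finitely
many open sets $O_i\subset\{D>R\}$, of diameter less than $r$, with no
point in more than $n+1$ of them. Choose $\eps_i\in C^\infty_c(O_i)$ with
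$0\leq\eps_i\leq t$ and $\max_i\eps_i=t$ on $K$.

Pick $y_i\in O_i$ and a pair $(\xi_i,A_i)$ adapted to $h(y_i)$ and
$h_*(y_i)$. Extend $h(y_i)$, $\xi_i$, and $A_i$ to $O_i$ with constant
coefficients in a chart of the fixed atlas, so that $\xi_i=d\psi_i$ for a
linear function $\psi_i$. Now corrugate on each $O_i$ in turn, using
$\psi_i$, $\eps_i$, and the polarization $A_i[\cdot]$ of the current
metric.

We claim that if $r$ is small, then whatever the frequencies, the distance
$D'$ from the output to $h_*$ satisfies
\[
D'\leq D-\frac\kappa{2n}\sum_i\eps_i^2+\eta.
\]
Indeed, $D'(y)$ is a continuous function of $h(y)$, $h_*(y)$, at most
$n+1$ triples $(h(y_i),\xi_i,A_i)$, and the corresponding values of
$\eps_i$ and $U$. These range over a compact set. If the claim failed for
a sequence $r\to0$, we could pass to a limit. Adaptedness is a closed
condition, so the limit would contradict Lemma \ref{algebra}.

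Thus $D'\leq D-\eta$ on $K$ and $D'\leq R+2$ elsewhere. The cost of this
pass is at most $(n+1)t\leq1/2$, and nothing has changed outside
$\{D>R\}$. Repeating the pass at most $B/\eta+1$ times proves the lemma.
\end{proof}

\subsection{Reaching the Target on an Open Set}

\begin{lemma}\label{hit}
There is $C_0=C_0(n)$, and for $0<t\leq\eps_0$ there is $q=q(n,t)>0$, such
that the following holds. Let $h$ and $h_*$ be smooth metrics with
$D=d(h,h_*)\leq R+2$, and let $F\subset\partial M$ be measurable. There is
a finite chain starting at $h$, with amplitudes at most $t$ in absolute
value and cost at most $C_0D$, whose output equals $h_*$ on an open set
$\Omega$ with $\mu(\Omega\cap F)\geq q\mu(F)$.
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be the space of inner products on $\R^n$ up to scale.
For each of $dy^1$, $dy^2$, $dy^3$, choose finitely many Euclidean
polarizations whose span contains all of them. List the resulting pairs as
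$(\xi_l,A_l)$, $1\leq l\leq K$. Let $\Phi_l^\eps:\mathcal{P}\to\mathcal{P}$
be the move \eqref{move} with covector $\xi_l$, polarization $A_l[\cdot]$,
and $U=\eps$. Then $\Phi_l^0$ is the identity, and the derivative of
$\Phi_l^\eps(h)$ at $\eps=0$ is represented by $A_l[h]$.

These derivatives span $T_h\mathcal{P}$. To see this, let $X$ be a trace
free quadratic form orthogonal to all of them. Then $X$ is a multiple of
$h$ on each of the hyperplanes $\ker dy^1$, $\ker dy^2$, $\ker dy^3$. The
multiples agree, since the hyperplanes meet nontrivially. A quadratic form
vanishing on three distinct hyperplanes is zero. So $X$ is a multiple of
$h$, and hence $X=0$.

The map $(\eps_1,\ldots,\eps_K)\mapsto\Phi_K^{\eps_K}\circ\cdots\circ
\Phi_1^{\eps_1}(h)$ is therefore a submersion at $0$. Restrict it to the
orthogonal complement of the kernel of its derivative, and apply the
inverse function theorem with $h$ as a parameter. We obtain smooth
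functions $\eps_l(h,h')$, defined near the diagonal and vanishing on it,
for which the composition takes $h$ to $h'$. On the ball of radius $R+3$
about the Euclidean inner product, they are defined for $d(h,h')\leq d_0$
and satisfy $\sum|\eps_l|\leq C_0d(h,h')$, with $d_0$ and $C_0$ depending
only on $n$. Fix an integer $J$ with $(R+2)/J<\min(d_0,t/C_0)$.

Choose finitely many disjoint coordinate domains in each of which the
class of $h_*$ is within distance $1$ of the Euclidean one. Let $O$ be
their union. We can arrange that some open $O'\Subset O$ has $\mu(O'\cap
F)\geq\mu(F)/2$. For $y\in O$, divide the geodesic from $h(y)$ to $h_*(y)$
into $J$ equal parts, and apply the functions $\eps_l$ to each part.
Geodesics in $\mathcal{P}$ depend smoothly on their endpoints. So we
obtain $JK$ smooth functions on $O$, each at most $t$ in absolute value,
whose absolute values sum to at most $C_0D$.

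Multiply these functions by a cutoff in $C^\infty_c(O)$, with values in
$[0,1]$ and equal to $1$ on $O'$. Use the products as the amplitudes of
$JK$ corrugations, with the corresponding coordinate functions as the
$\psi_i$ and the polarizations $A_l[\cdot]$ of the current metric. By
Proposition \ref{model}(c), the output equals $h_*$ on
\[
\Omega=\{y\in O':\lambda_i\psi_i(y)\in I+2\pi\mathbb{Z}\text{ for all }i\}.
\]
As $\lambda\to\infty$, the indicator function of $\{\lambda\psi_i\in
I+2\pi\mathbb{Z}\}$ converges weakly to $|I|/2\pi$. So for successively
large frequencies, each condition retains at least the fraction $|I|/4\pi$
of what remains of $O'\cap F$. We may take $q=\frac12(|I|/4\pi)^{JK}$.
\end{proof}

\subsection{The Iteration}

Let $B_0=(1+2C_0)(R+2)$, and suppose that $D=d(h,h_*)\leq B$ with $B\geq
B_0$. A \emph{round} consists of the chain of Lemma \ref{return} followed
by that of Lemma \ref{hit} with $F=\supp D$. All its metrics are within
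$B+1$ of $h_*$. Because the first chain acts only where $D>R$, the cost of
a round is at most $C_2D$, where $C_2=C_2(n,B,t)$. The distance $D'$ from
the output to $h_*$ therefore satisfies
\begin{equation}\label{round}
D'\leq B_0,\qquad D'\leq(1+2C_2)D,\qquad
\mu(\supp D')\leq(1-q)\,\mu(\supp D).
\end{equation}
If $\int D\,d\mu\leq s$ at the start, then the integral of the total cost
of any number of consecutive rounds is at most
\[
\Gamma_{B,t}(s)=C_2\sum_{i\geq0}\min\bigl\{(1+2C_2)^is,\
B(1-q)^i\mu(\partial M)\bigr\}.
\]
This is finite, and it tends to zero with $s$ by dominated convergence.

\begin{proof}[Proof of Proposition \ref{steer}]
Let $B=B_0+2B_1$ and $t_k=t/k$. Choose $s_k$ decreasing to zero with
$\Gamma_{B,t_k}(3s_k)\leq2^{-k}$. Choose smooth metrics $h^{(k)}$ with
\[
d(h^{(k)},h_0)\leq B_1,\qquad\int d(h^{(k)},h)\,d\mu\leq s_{k+1}.
\]
To find them, write $h=h_0(e^{2S}\cdot,\cdot)$, mollify $S$ in local
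orthonormal frames, and use a partition of unity. If $h$ is smooth, take
$h^{(k)}=h$.

Begin with any one corrugation whose amplitude is at most $t$ and not
identically zero. Then, for $k=1,2,\ldots$, perform one or more rounds
with target $h^{(k)}$ and amplitude bound $t_k$. Stop when the distance
$D$ to $h^{(k)}$ satisfies $\int D\,d\mu\leq s_{k+1}$ and $\mu(\supp
D)\leq2^{-k}$. By \eqref{round}, this takes finitely many rounds.

At the start of stage $k$ the distance to $h^{(k)}$ is at most $B$, so
every metric in the chain is within $B+1+B_1$ of $h_0$. This is (a). For
$k\geq2$ the integral of that distance is at most $3s_k$, so the cost of
stage $k$ has integral at most $2^{-k}$. This gives (b). The total cost is
then finite almost everywhere, so $h_j$ converges almost everywhere. The
limit is $h$, since the outputs of the stages converge to $h$ in $L^1$.
This is (c).

If $h$ is smooth, the sets $\supp D$ at the ends of the stages are closed
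and decreasing, and their intersection $Z$ is null. Outside any one of
them, all later amplitudes vanish. This is (d).

Finally, discard the corrugations whose amplitude is identically zero. For
any other corrugation, Proposition \ref{model}(c) shows that the $C^1$
norm of the output tends to infinity with the frequency. So at large
frequency the output does not agree with $h$ almost everywhere. By (c),
the chain cannot end.
\end{proof}

\section{Existence and Failure of Regularity}\label{Proofs}

We now combine Propositions \ref{graft} and \ref{steer} to prove the main
theorems, which we restate as we come to them.

\subsection{The Limit Metric}

Let $g_0$ be admissible with boundary metric $h_0$. Consider an infinite
chain $h_0,h_1,\ldots$ with $d(h_j,h_0)\leq B$ and amplitudes
$|\eps_j'|\leq t$. Proposition \ref{graft} gives admissible metrics
\[
g_{j+1}=g_j+e_j+k_j,\qquad e_j=\rho^{-2}E_j,
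\]
with boundary metrics $h_{j+1}$. Let $b_j^y=\rho^{-2}(d\rho^2+h_j(y))$ be
the hyperbolic metric obtained by freezing $h_j$ at $y$ in a chart of the
fixed atlas.

At step $j$, once the data of the corrugation are known, we make three
choices in order. First we choose $\eta_j>0$, with
$\eta_j\leq\eta_{j-1}/2$ if $j\geq1$. Next we choose $\tau_j>0$, with
$\tau_j\leq\tau_{j-1}/2$ if $j\geq1$, so small that
\begin{equation}\label{choice1}
|g_j-b_j^y|_2(y',\rho)\leq\eta_j,\qquad
|\eps_j'(y')-\eps_j'(y)|\leq\eta_j
\end{equation}
whenever $\rho\leq\tau_j$ and $|y'-y|\leq(j+1)\tau_j$. Last, using
\eqref{edecay}, \eqref{esize}, and Proposition \ref{graft}, we take the
frequency $\lambda_j$ so large that
\begin{equation}\label{choice2}
\begin{gathered}
\|k_j\|_{j+2}\leq\eta_j,\qquad
|e_j|_{j+2}\leq\eta_j\ \text{ on }\{\rho\geq\tau_j\},\\
|e_j|_2\leq C_1|\eps_j'|+\eta_j,\qquad
\int_{\Mb}|\partial E_j|\leq C_1\int_{\partial M}|\eps_j'|+\eta_j.
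\end{gathered}
\end{equation}
The constant $C_1$ depends on $B$, but not on $j$ or $t$. We remain free
to take each $\eta_j$ and $\tau_j$ smaller and each $\lambda_j$ larger.

\begin{lemma}\label{limit}
The metrics $g_j$ converge smoothly on compact sets to a tensor $g_+$. On
$\{\rho\geq\tau_j\}$ we have $|g_+-g_j|_2\leq4\eta_j$. If
$\tau_{j+1}\leq\rho\leq\tau_j$ and $|y'-y|\leq(j+1)\tau_j$, then
\begin{equation}\label{layer}
|g_+-b_j^y|_2(y',\rho)\leq C\bigl(|\eps_j'(y)|+\eta_j\bigr),
\end{equation}
where $C$ depends only on $g_0$ and $B$. Given $\delta>0$, if $t$ and
$\eta_0$ are small in terms of $g_0$, $B$, and $\delta$, then $g_+$ is an
Einstein metric whose sectional curvatures on $\{\rho\leq\tau_0\}$ are
within $\delta/2$ of $-1$. It is bi-Lipschitz to $g_0$, with constant
depending only on $g_0$ and $B$.
\end{lemma}

\begin{proof}
The first two statements follow by summing the first line of
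\eqref{choice2}. For \eqref{layer}, write
\[
g_+-b_j^y=(g_+-g_{j+1})+k_j+e_j+(g_j-b_j^y)
\]
and use \eqref{choice1} and \eqref{choice2}. The metrics $b_j^y$ have
curvature $-1$, and in rescaled charts they lie in a compact family
determined by $h_0$ and $B$. Thus $g_+$ is close to one of them in $C^2$
near each point with $\rho\leq\tau_0$, and is close to $g_0$ elsewhere.
This gives positivity and the stated bounds. The Einstein equation passes
to the limit.
\end{proof}

\subsection{Existence}

\medskip
\noindent\textbf{Theorem \ref{thmA}.} \emph{\StatementA}

\medskip
\noindent\textbf{Theorem \ref{thmD}.} \emph{\StatementD}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmD}]
For Theorem \ref{thmA}, let $g_0$ be the hyperbolic metric. In either case
$g_0$ is admissible, with some boundary metric $h_0$. Multiply $h$ by a
function so that it has the volume density of $h_0$, and take the chain of
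Proposition \ref{steer}. The bound $B$ given by part (a) of that
proposition does not depend on $t$. So we can choose $t$ and $\eta_0$
small enough for Lemma \ref{limit}, and we obtain an $L^\infty$
conformally compact Einstein metric $g_+$ with the required bi-Lipschitz
bound.

For almost every $y$ we have $\eps_j'(y)\to0$ and $h_j(y)\to h(y)$. Fix
such a $y$ and a cone $|y'-y|\leq a\rho$. For $j\geq a$, the estimate
\eqref{layer} holds on the part of the cone with
$\tau_{j+1}\leq\rho\leq\tau_j$. Hence $\rho^2g_+$ tends to $d\rho^2+h(y)$
in the cone, and $g_+$ has conformal infinity $[h]$. Letting $\eta_0$ and
$\tau_0$ tend to zero proves Theorem \ref{thmD}.

When $g_0$ is hyperbolic, Lemma \ref{limit} gives the curvature bound on
all of $M$ for small $\eta_0$. The curvatures tend to $-1$ by
\eqref{layer}, since $\sup|\eps_j'|\to0$. Finally,
\[
\rho^2g_+=\rho^2g_0+\sum_jE_j+\sum_j\rho^2k_j.
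\]
We have $|\partial(\rho^2k_j)|\leq C\eta_j\rho^{-1/2}$, and
$\sum\int|\partial E_j|<\infty$ by \eqref{choice2} and Proposition
\ref{steer}(b). So $\rho^2g_+\in W^{1,1}$. Its trace is its limit along
almost every segment $y=\mathrm{const}$, which is the nontangential limit.
\end{proof}

\subsection{Failure of Regularity and Uniqueness}

\medskip
\noindent\textbf{Theorem \ref{thmB}.} \emph{\StatementB}

\begin{proof}[Proof of Theorem \ref{thmB}]
Construct $g_+$ as above, and let $Z$ be the set in Proposition
\ref{steer}(d). Near a boundary point outside $Z$, for some $j$ we have
$h_j=h$ and $g_+=g_j+\sum_{i\geq j}k_i$. The sum converges in every
$\X^m$, so $|g_+-b_h|_m=O(\rho^{1/2})$ there. In particular $\rho^2g_+$ is
$C^{0,1/2}$ up to the boundary near that point. Biquard and Herzlich
\cite[Th\'eor\`eme 1]{BH} prove that an Einstein metric on a half ball
which differs from $b_h$ by an element of $C^{1,\alpha}_s$, with $h$
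smooth and $s>0$, is polyhomogeneous in suitable coordinates. This gives
the last assertion.

We now refine the choices so that the curvature converges slowly. At step
$j$, pick $y_0$ with $\eps_j'(y_0)\neq0$. By Proposition \ref{model}(a),
the model $G$ frozen at $y_0$ has, at some $(x_*,\theta_*)$, a sectional
curvature differing from $-1$ by $3\sigma_j>0$. The number $\sigma_j$ does
not depend on $\lambda_j$. Choose a point $P_j=(y,\rho)$ with
\[
\lambda_j|d\psi|_{h_j}(y_0)\rho=x_*,\qquad
\lambda_j\psi(y)\in\theta_*+2\pi\mathbb{Z},\qquad|y-y_0|=O(1/\lambda_j).
\]
By \eqref{frozen} and Proposition \ref{graft}, for large $\lambda_j$ the
metric $g_{j+1}$ has a sectional curvature at $P_j$ differing from $-1$ by
at least $2\sigma_j$. We also take $\lambda_j$ so large that
$\rho(P_j)\leq\min(\tau_j,\sigma_j^{j+1})$. Then we choose $\eta_{j+1}$
small and $\tau_{j+1}\leq\rho(P_j)$. By Lemma \ref{limit}, some sectional
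curvature $K$ of $g_+$ at $P_j$ satisfies
\[
|K+1|\geq\sigma_j\geq\rho(P_j)^{1/(j+1)}.
\]

Thus $K+1$ is not $O(\rho^a)$ for any $a>0$. Near infinity, the distance
from a base point is comparable to $|\log\rho|$, so the curvatures of
$g_+$ do not approach $-1$ at any exponential rate in the distance. For a
$C^2$ conformally compact Einstein metric with defining function $\rho'$,
the conformal change formula gives $K+1=O(\rho')$, which is such a rate.
Hence $g_+$ is not isometric to one.

Finally, $\sup|K+1|>0$ for each metric so constructed. Repeating the
construction with $\delta$ smaller than this number gives a new isometry
class, and so there are infinitely many.
\end{proof}

\subsection{Classical Solutions}

\medskip
\noindent\textbf{Theorem \ref{thmC}.} \emph{\StatementC}

\begin{proof}[Proof of Theorem \ref{thmC}]
The statement is unaffected if $h$ and $h'$ are multiplied by the same
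positive function. So we may assume that $h$ has the volume density of the
round metric $h_0$. Starting from $h_0$, perform rounds with target $h$
and amplitude bound $t$ until the set where the output differs from $h$
has measure less than $\delta$. This is possible by \eqref{round}. Then
apply Lemma \ref{return} once more, which does not enlarge that set. The
final metric $h'$ satisfies $d(h',h)\leq R+2$, so the comparison holds
with $\Lambda=e^{2(R+2)}$.

The metrics of this finite chain are bounded independently of $t$. Extend
it by corrugations of amplitude zero, for which we take $g_{j+1}=g_j$, and
apply Lemma \ref{limit} with $g_0$ hyperbolic and with $t$ and $\eta_0$
small. The limit is an admissible metric with boundary metric $h'$ and
with sectional curvatures within $\delta/2$ of $-1$. Lemma \ref{upgrade}
replaces it by a $C^2$ conformally compact Einstein metric with conformal
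infinity $[h']$ and with sectional curvatures within $\delta$ of $-1$.
\end{proof}

\begin{thebibliography}{MWYZ26}

\bibitem[AB60]{AB} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem
for variable metrics}, Ann. of Math. \textbf{72} (1960), 385--404.

\bibitem[And03]{And03} M. T. Anderson, \emph{Boundary regularity,
uniqueness and non-uniqueness for AH Einstein metrics on 4-manifolds},
Adv. Math. \textbf{179} (2003), 205--249.

\bibitem[And08]{And08} M. T. Anderson, \emph{Einstein metrics with
prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal.
\textbf{18} (2008), 305--366.

\bibitem[BH14]{BH} O. Biquard and M. Herzlich, \emph{Analyse sur un
demi-espace hyperbolique et poly-homog\'en\'eit\'e locale}, Calc. Var.
Partial Differential Equations \textbf{51} (2014), 813--848.

\bibitem[Biq00]{Biquard} O. Biquard, \emph{M\'etriques d'Einstein
asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).

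\bibitem[BL18]{BL} E. Bahuaud and J. M. Lee, \emph{Low regularity
Poincar\'e--Einstein metrics}, Proc. Amer. Math. Soc. \textbf{146} (2018),
2239--2252.

\bibitem[Bur89]{Burnett} G. A. Burnett, \emph{The high-frequency limit in
general relativity}, J. Math. Phys. \textbf{30} (1989), 90--96.

\bibitem[CDLS05]{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee, and D. N.
Skinner, \emph{Boundary regularity of conformally compact Einstein
metrics}, J. Differential Geom. \textbf{69} (2005), 111--136.

\bibitem[CG25]{CG} S.-Y. A. Chang and Y. Ge, \emph{On the problem of
filling by a Poincar\'e--Einstein metric in dimension 4},
arXiv:2509.18430.

\bibitem[CP25]{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness
of smooth solutions of the Navier--Stokes equations from critical data},
arXiv:2503.14699.

\bibitem[DGP15]{DGP} A. Donos, J. P. Gauntlett, and C. Pantelidou,
\emph{Conformal field theories in $d=4$ with a helical twist}, Phys. Rev.
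D \textbf{91} (2015), 066003.

\bibitem[FG85]{FG} C. Fefferman and C. R. Graham, \emph{Conformal
invariants}, Ast\'erisque, hors s\'erie (1985), 95--116.

\bibitem[GH17]{GH} M. J. Gursky and Q. Han, \emph{Non-existence of
Poincar\'e--Einstein manifolds with prescribed conformal infinity}, Geom.
Funct. Anal. \textbf{27} (2017), 863--879.

\bibitem[GHS21]{GHS} M. J. Gursky, Q. Han, and S. Stolz, \emph{An
invariant related to the existence of conformally compact Einstein
fillings}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem[GL91]{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with
prescribed conformal infinity on the ball}, Adv. Math. \textbf{87} (1991),
186--225.

\bibitem[Gro86]{Gromov} M. Gromov, \emph{Partial differential relations},
Springer, 1986.

\bibitem[Hel08]{Hel} D. W. Helliwell, \emph{Boundary regularity for
conformally compact Einstein metrics in even dimensions}, Comm. Partial
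Differential Equations \textbf{33} (2008), 842--880.

\bibitem[Jin21]{Jin} X. Jin, \emph{Boundary estimate of asymptotically
hyperbolic Einstein manifolds of even dimension}, arXiv:2110.09830.

\bibitem[Lee06]{Lee} J. M. Lee, \emph{Fredholm operators and Einstein
metrics on conformally compact manifolds}, Mem. Amer. Math. Soc.
\textbf{183} (2006), no. 864.

\bibitem[Lor26]{Loren} J. Loren, \emph{Sharp Yamabe bounds for spherical
three-space forms via four-dimensional Poincar\'e--Einstein compactness},
arXiv:2610.18793.

\bibitem[LQS17]{LQS} G. Li, J. Qing, and Y. Shi, \emph{Gap phenomena and
curvature estimates for conformally compact Einstein manifolds}, Trans.
Amer. Math. Soc. \textbf{369} (2017), 4385--4413.

\bibitem[M\v{S}03]{MS} S. M\"uller and V. \v{S}ver\'ak, \emph{Convex
integration for Lipschitz mappings and counterexamples to regularity},
Ann. of Math. \textbf{157} (2003), 715--742.

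\bibitem[MWYZ26]{MWYZ} L. Mazurowski, T. Wang, X. Yao, and X. Zhou,
\emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of
lens spaces}, arXiv:2611.08957.

\bibitem[Nas54]{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of
Math. \textbf{60} (1954), 383--396.

\bibitem[Qin03]{Qing} J. Qing, \emph{On the rigidity for conformally
compact Einstein manifolds}, Int. Math. Res. Not. (2003), 1141--1153.

\bibitem[Wit98]{Witten} E. Witten, \emph{Anti de Sitter space and
holography}, Adv. Theor. Math. Phys. \textbf{2} (1998), 253--291.

\end{thebibliography}

\end{document}
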